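\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Go}{\mathcal{G}^{(0)}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\red}{\mathrm{red}}

\title{Amenability and growth of Hermitian groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that quasi-Hermitian groupoids are amenable, which strengthens the weak containment theorem of Austad and Ortega. An \'etale groupoid, and in particular a discrete group, is quasi-Hermitian if and only if it has subexponential growth. For an \'etale groupoid $\G$ with any twist $\sigma$, the algebra $\ell^1(\G,\sigma)$ is Hermitian if and only if the orbits are discrete and the twisted isotropy algebras are Hermitian, and in that case $\G$ is amenable. In contrast, we construct non-amenable locally compact groups with a Hermitian twisted convolution algebra.
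\end{abstract}

\maketitle

\section{Introduction}

A Banach $*$-algebra is Hermitian when its self-adjoint elements have real spectrum. For convolution algebras this is an abstract form of Wiener's lemma, and deciding when it holds is an old problem in harmonic analysis. If real spectrum is required only of compactly supported self-adjoint functions, the underlying group or groupoid is called quasi-Hermitian.

Groups of subexponential growth are quasi-Hermitian \cite{Hul,Palma}, while discrete groups containing a free semigroup on two generators are not \cite{Jen}. Samei and Wiersma \cite{SaWi} proved that quasi-Hermitian locally compact groups are amenable, and that the elementary amenable discrete ones have subexponential growth. Recently Omland \cite{Oml} showed that a discrete group is Hermitian if and only if it is FC-hypercentral. His construction uses infinitely supported functions, so it does not decide which groups are quasi-Hermitian.

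Austad and Ortega \cite{AO} took up the problem for a locally compact groupoid $\G$ with a continuous $2$-cocycle $\sigma$. Their main theorem \cite[Theorem 3.11]{AO} says that $C^*(\G,\sigma)=C^*_r(\G,\sigma)$ whenever $\G$ is $\sigma$-quasi-Hermitian. For groupoids this weak containment property is strictly weaker than amenability \cite{Will}, so one would like to have amenability as the conclusion. We show that this is possible when there is no twist, and for Hermitian \'etale groupoids with any twist, but not in general.

Section \ref{sec:prelim} fixes notation and states the results that we use.

In Section \ref{sec:amen} we prove that \emph{every quasi-Hermitian groupoid is topologically amenable} (Theorem \ref{thm:amen}). The proof shows that reversible random walks on such a groupoid have zero speed.

In Section \ref{sec:growth} we prove that \emph{an \'etale groupoid is quasi-Hermitian if and only if it has subexponential growth} (Theorem \ref{thm:growth}). To our knowledge this is new even for discrete groups. It is stronger than amenability, which follows from subexponential growth \cite{AuBo}.

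Section \ref{sec:twist} treats \'etale groupoids with a twist. We show that \emph{$\ell^1(\G,\sigma)$ is Hermitian if and only if all orbits are discrete and all the algebras $\ell^1(\G^x_x,\sigma_x)$ are Hermitian, and that $\G$ is then amenable} (Theorem \ref{thm:herm}). On the way we prove that $\sigma$-quasi-Hermitian discrete groups are amenable.

Finally, in Section \ref{sec:example} we construct \emph{a non-amenable locally compact group $G$ and a continuous cocycle $\sigma$ for which $L^1(G,\sigma)$ is Hermitian} (Theorem \ref{thm:example}). So in the full generality of \cite[Theorem 3.11]{AO}, weak containment cannot be replaced by amenability.

One case is left open. We do not know whether an \'etale groupoid that is only $\sigma$-quasi-Hermitian, for a non-trivial $\sigma$, must be amenable or have subexponential growth.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hermitian Banach $*$-algebras}

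We write $\A^+$ for the algebra obtained by adjoining a unit to a Banach $*$-algebra $\A$. The Hermitian property passes to closed $*$-subalgebras and to quotients by closed $*$-ideals \cite{Palmer}, and to the matrix algebras $M_n(\A)$ \cite{Lep}. By taking adjoints, $\A$ is Hermitian as soon as $z-h$ is left invertible in $\A^+$ for all $h=h^*\in\A$ and $z\in\C\setminus\R$. We will check this with the following lemma.

\begin{lemma}\label{lem:corner}
Let $\pi$ be a $*$-representation of $\A$ on a Hilbert space $\mathcal H$, and let $\mathcal P$ be a set of self-adjoint idempotents in $\A$. Suppose that for each $P\in\mathcal P$, an element $c\in P\A P$ is invertible in $P\A P$ whenever $\pi(c)$ is invertible on $\pi(P)\mathcal H$. Let $y=z-h$ with $h=h^*\in\A$ and $z\notin\R$. If $1-gy$ lies in the closure of $\bigcup_{P\in\mathcal P}\A P$ for some $g\in\A^+$, then $y$ is left invertible in $\A^+$.
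\end{lemma}

\begin{proof}
Write $1-gy=j_0+j_1$ with $j_0\in\A P$ and $\|j_1\|<1$, and put $t=(1-j_1)^{-1}j_0$. Then $t=tP$, and $1-t$ belongs to the left ideal $\mathcal L=\A^+y$. Hence so do $yt=y-y(1-t)$ and $P-Pt$, and
\[
c=(yt)^*(yt)+(P-Pt)^*(P-Pt)\in\mathcal L\cap P\A P.
\]
For $\xi\in\pi(P)\mathcal H$ we have
\[
\langle\pi(c)\xi,\xi\rangle\geq|\operatorname{Im}z|^2\|\pi(t)\xi\|^2+\|\xi-\pi(Pt)\xi\|^2,
\]
while $\|\xi\|\leq\|\pi(t)\xi\|+\|\xi-\pi(Pt)\xi\|$. So $c$ is invertible in $P\A P$. Thus $P\in\mathcal L$, then $t\in\mathcal L$, and finally $1\in\mathcal L$.
\end{proof}

\subsection{Groupoids and their algebras}

Throughout, $\G$ is a second-countable locally compact Hausdorff groupoid with a Haar system $\{\lambda_x\}_{x\in\Go}$, and $\sigma$ is a normalized continuous $\T$-valued $2$-cocycle. As in \cite{AO}, the measure $\lambda_x$ has support $\G_x=s^{-1}(x)$ and the system is invariant under right translations. We put $\G^x=r^{-1}(x)$ and $\lambda(g)(x)=\int g\,d\lambda_x$. The operations on $C_c(\G,\sigma)$ are
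\[
(f\star g)(\gamma)=\int\sigma(\gamma\alpha^{-1},\alpha)f(\gamma\alpha^{-1})g(\alpha)\,d\lambda_{s(\gamma)}(\alpha),\qquad
f^*(\gamma)=\overline{\sigma(\gamma^{-1},\gamma)f(\gamma^{-1})},
\]
and $f^n$ always denotes a convolution power. The algebra $L^1(\G,\sigma)$ is the completion for the norm
\[
\|f\|_I=\sup_{x\in\Go}\max\{\lambda(|f|)(x),\lambda(|f^*|)(x)\},
\]
and $r_{L^1}$ is its spectral radius. For \'etale groupoids we use counting measures and write $\ell^1(\G,\sigma)$. Left convolution defines contractive representations of $L^1(\G,\sigma)$ on $L^1(\G_x)$ and $L^2(\G_x)$. The supremum over $x$ of the operator norms on $L^2(\G_x)$ is the norm $\|\cdot\|_\red$ of $C^*_r(\G,\sigma)$.

The groupoid is \emph{$\sigma$-quasi-Hermitian} if every self-adjoint $f\in C_c(\G,\sigma)$ has real spectrum in $L^1(\G,\sigma)$. We omit $\sigma$ when it is trivial. The next result is \cite[Proposition 3.10 and Corollary 3.12]{AO}, which extends \cite{SaWi}.

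\begin{prop}\label{prop:AO}
The groupoid $\G$ is $\sigma$-quasi-Hermitian if and only if $r_{L^1}(f)=\|f\|_\red$ for all self-adjoint $f\in C_c(\G,\sigma)$. In that case every $f\in C_c(\G,\sigma)$ has the same spectrum in $L^1(\G,\sigma)$ and in $C^*_r(\G,\sigma)$, so that $r_{L^1}(f)\leq\|f\|_\red$. If $L^1(\G,\sigma)$ is Hermitian, the two spectra agree for every $f\in L^1(\G,\sigma)$.
\end{prop}

\subsection{Amenability}\label{sub:amen}

A probability measure $\mu$ on $\Go$ is \emph{quasi-invariant} if $\nu=\int\lambda_x\,d\mu(x)$ is equivalent to its image $\nu^{-1}$ under inversion. For a Borel function $g\geq0$ put
\[
D_g(\gamma)=\int|g(\alpha\gamma^{-1})-g(\alpha)|\,d\lambda_{s(\gamma)}(\alpha).
\]
The groupoid is \emph{measurewise amenable} if for each quasi-invariant $\mu$ there are Borel functions $g_j\geq0$ such that $\lambda(g_j)\leq1$, $\lambda(g_j)\to1$ weak$^*$ in $L^\infty(\mu)$, and $D_{g_j}\to0$ weak$^*$ in $L^\infty(\nu)$ \cite[Proposition 3.2.14]{ADR}. Truncation makes the $g_j$ bounded if desired. Measurewise amenability is equivalent to topological amenability, by \cite{ADR} for \'etale groupoids and by Kranz \cite[Theorem A]{Kra} in general. We therefore just say \emph{amenable}.

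\section{Quasi-Hermitian groupoids are amenable}\label{sec:amen}

In this section the twist is trivial. We apply the Chebyshev polynomial method of Carne and Varopoulos \cite{Car,Var} in $L^1$ instead of $L^2$, where it bounds the whole tail of a random walk. We then pass from zero speed to amenability by the entropy method, as in \cite{KV,Kai}.

Fix a relatively compact symmetric open set $K\subseteq\G$, and a compact symmetric neighbourhood $L$ of $\overline K$ with $s(L)\subseteq L$. Let $|\gamma|$ be the least $j\geq1$ with $\gamma\in L^j$, or $\infty$ if there is none.

There is $C\geq1$ such that
\begin{equation}\label{eq:vol}
\lambda_x(L^j)\leq C^j\qquad(x\in\Go,\ j\geq1).
\end{equation}
Indeed, let $M$ be a compact symmetric neighbourhood of $s(L)$ in $\G$, let $c=\inf_{x\in s(L)}\lambda_x(M)>0$, and let $b=1_{MLM}$. If $\gamma=\gamma_j\cdots\gamma_1$ with $\gamma_i\in L$, restrict the $i$-th variable in the integral defining $b^j(\gamma)$ to $M\gamma_i\cdots\gamma_1$. This gives $b^j(\gamma)\geq c^{j-1}$. Since $\lambda(b^j)\leq(\sup\lambda(b))^j$, we get \eqref{eq:vol}.

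\begin{lemma}\label{lem:tail}
Let $\G$ be quasi-Hermitian. Let $q\geq0$ be continuous and supported in $L$, with $\lambda(q)\leq1$, and put $f(\gamma)=\sqrt{q(\gamma)q(\gamma^{-1})}$. For every $\ell>0$ there is $C'$ such that
\[
\int_{|\gamma|>\ell n}f^n(\gamma)\,d\lambda_x(\gamma)\leq C'e^{-\ell^2n/3}\qquad(x\in\Go,\ n\geq1).
\]
\end{lemma}

\begin{proof}
For $\xi,\zeta\in L^2(\G_x)$, the Cauchy--Schwarz inequality gives
\[
|\langle f\star\xi,\zeta\rangle|^2\leq\iint q(\gamma\alpha^{-1})|\xi(\alpha)|^2\cdot\iint q(\alpha\gamma^{-1})|\zeta(\gamma)|^2\leq\|\xi\|^2\|\zeta\|^2.
\]
So $f=f^*$ has $\|f\|_\red\leq1$, and its spectrum in $L^1(\G)$ lies in $[-1,1]$ by Proposition \ref{prop:AO}. The Chebyshev polynomial $T_k$ is bounded by $e^{\varepsilon k}$ on the ellipse $\{\cos\theta:\operatorname{Im}\theta=\varepsilon\}$, which surrounds $[-1,1]$. By Cauchy's formula, $\|T_k(f)\|\leq C_\varepsilon e^{\varepsilon k}$ in $L^1(\G)^+$ for each $\varepsilon>0$.

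Let $S_n$ be the simple random walk on $\Z$. Expanding $\cos^n\theta$ gives $f^n=\E\,T_{|S_n|}(f)$. As $T_k(f)$ is a scalar plus a function supported in $L^k$, only the terms with $|S_n|>\ell n$ contribute to the integral. It is therefore at most
\[
C_\varepsilon e^{\varepsilon n}\,\Prob(|S_n|>\ell n)\leq2C_\varepsilon e^{\varepsilon n-\ell^2n/2}.
\]
Take $\varepsilon=\ell^2/6$.
\end{proof}

Now let $\mu$ be a quasi-invariant probability measure with $\nu(K)>0$. Choose a strictly positive Borel version of $d\nu^{-1}/d\nu$ and put $w=1_K\min\{1,d\nu^{-1}/d\nu\}$. The measure $w\nu$ is the minimum of $1_K\nu$ and $1_K\nu^{-1}$. Its normalization $\pi$ is thus a probability measure that is invariant under inversion and equivalent to $1_K\nu$.

Put $m=s_*\pi=r_*\pi$. Define $p=w/(\lambda(w)\circ s)$ on $K$ and $p=0$ elsewhere. Then $\lambda(p)=1_{s(K)}$ and $\pi=\int p\lambda_x\,dm(x)$. Also $\log p\in L^1(\pi)$, because $w\log w$ and $\lambda(w)\log\lambda(w)$ are bounded.

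Let $\gamma_1,\gamma_2,\dots$ be the Markov chain in which $\gamma_1$ has law $\pi$ and, given the past, $\gamma_{i+1}$ has law $p\lambda_{r(\gamma_i)}$. It is stationary. Since $\pi$ is invariant under inversion, $(\gamma_1,\dots,\gamma_n)$ and $(\gamma_n^{-1},\dots,\gamma_1^{-1})$ have the same law. Given $s(\gamma_1)=x$, the product $X_n=\gamma_n\cdots\gamma_1$ has law $p^n\lambda_x$.

\begin{prop}\label{prop:speed}
If $\G$ is quasi-Hermitian, then $\E|X_n|=o(n)$.
\end{prop}

\begin{proof}
Let $\eta>0$. We first find $q$ as in Lemma \ref{lem:tail} with $\int\log^+(p/q)\,d\pi\leq\eta$. Choose non-negative $q_j\in C_c(K)$ converging to $p$ in $L^1(\int\lambda_x\,dm)$. After passing to a subsequence, $q_j\to p$ and $\lambda(q_j)\circ s\to1$ almost everywhere for $\pi$. Choose a continuous $\kappa\geq0$, supported in $L$ and positive on $\overline K$, with $\lambda(\kappa)\leq1$. Put
\[
q=(1-\delta)\frac{q_j}{\max\{1,\lambda(q_j)\circ s\}}+\delta\kappa.
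\]
By dominated convergence, $\limsup_j\int\log^+(p/q)\,d\pi\leq-\log(1-\delta)$. So a small $\delta$ and a large $j$ will do.

Let $f$ be as in Lemma \ref{lem:tail} and fix $\ell>0$. Let $B_n$ be the event $|X_n|>\ell n$, and put $W_n=\prod_{i=1}^nf(\gamma_i)/p(\gamma_i)$. The lemma gives $\E(W_n1_{B_n})\leq C'e^{-\ell^2n/3}$. On $K$ we have $\log(f/p)\geq a-u$, where
\[
a(\gamma)=\tfrac12\log\frac{p(\gamma^{-1})}{p(\gamma)},\qquad
u(\gamma)=\tfrac12\log^+\frac{p(\gamma)}{q(\gamma)}+\tfrac12\log^+\frac{p(\gamma^{-1})}{q(\gamma^{-1})}.
\]
Note that $\int u\,d\pi\leq\eta$. Time reversal preserves $B_n$ and changes the sign of $\sum_{i\leq n}a(\gamma_i)$. Hence, by Markov's inequality,
\begin{align*}
\Prob(B_n)&\leq2\,\Prob\Big(B_n,\ \sum_{i\leq n}a(\gamma_i)\geq0\Big)\\
&\leq2\,\Prob\big(B_n,\ W_n\geq e^{-\ell^2n/4}\big)+2\,\Prob\Big(\sum_{i\leq n}u(\gamma_i)>\ell^2n/4\Big)\\
&\leq2C'e^{-\ell^2n/12}+8\eta/\ell^2.
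\end{align*}
As $\eta$ is arbitrary, $\Prob(B_n)\to0$ for every $\ell>0$. Since $|X_n|\leq n$, the result follows.
\end{proof}

\begin{thm}\label{thm:amen}
Let $\G$ be a second-countable locally compact Hausdorff groupoid with a Haar system. If $\G$ is quasi-Hermitian, then $\G$ is amenable.
\end{thm}

\begin{proof}
Keep the notation above and put $H_n=-\E\log p^n(X_n)$. This is finite. Indeed, $\E\log^-p^n(X_n)<\infty$ by \eqref{eq:vol}. Moreover
\[
p^{n+1}(\alpha)=\int p^n(\alpha\gamma^{-1})p(\gamma)\,d\lambda_{s(\alpha)}(\gamma),
\]
so convexity of $t\log^+t$ and stationarity show that $\E\log^+p^n(X_n)$ is non-increasing in $n$. It is finite for $n=1$.

The function $v(\gamma)=(2C)^{-|\gamma|}$ satisfies $\lambda(v)\leq1$ by \eqref{eq:vol}. Jensen's inequality gives $\E\log(v(X_n)/p^n(X_n))\leq0$. Therefore, by Proposition \ref{prop:speed},
\[
H_n\leq\log(2C)\,\E|X_n|=o(n).
\]

Given $\gamma_1=\gamma$, the variable $X_{n+1}$ has density $p^n(\,\cdot\,\gamma^{-1})$ on $\G_{s(\gamma)}$. By stationarity,
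\[
H_{n+1}-H_n=\E\log\frac{p^n(X_{n+1}\gamma_1^{-1})}{p^{n+1}(X_{n+1})}.
\]
This is the $\pi$-average of the relative entropy of $p^n(\,\cdot\,\gamma^{-1})$ with respect to $p^{n+1}$ on $\G_{s(\gamma)}$. Pinsker's inequality yields
\[
\int\|p^n(\,\cdot\,\gamma^{-1})-p^{n+1}\|_{L^1(\G_{s(\gamma)})}\,d\pi(\gamma)\leq\sqrt{2(H_{n+1}-H_n)}.
\]
Hence $g=\frac1N\sum_{n=1}^Np^n$ satisfies $\lambda(g)=1_{s(K)}$ and
\[
\int D_g\,d\pi\leq\frac2N+\sqrt{\frac{2(H_{N+1}-H_1)}N},
\]
which tends to $0$ as $N\to\infty$.

Finally, let $\mu$ be any quasi-invariant probability measure, and let $K$ run through a sequence $K_j$ increasing to $\G$. As $\pi$ is equivalent to $1_K\nu$, we obtain $g_j\geq0$ with $\lambda(g_j)=1_{s(K_j)}$ and $\nu\{\gamma\in K_j:D_{g_j}(\gamma)>2^{-j}\}<2^{-j}$. Then $\lambda(g_j)\to1$ and $D_{g_j}\to0$ boundedly and almost everywhere. So $\G$ is measurewise amenable, and hence amenable by Section \ref{sub:amen}.
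\end{proof}

\begin{rmk}
Amenability does not depend on the Haar system and implies weak containment for every twist \cite{ADR,SiWi}. So a quasi-Hermitian groupoid has the weak containment property for all twists and all Haar systems.
\end{rmk}

\section{Quasi-Hermitian \'etale groupoids have subexponential growth}\label{sec:growth}

Let $\G$ be \'etale. For a compact set $K\subseteq\G$ put $\beta_K(k)=\sup_x|K^k\cap\G_x|$. This function is submultiplicative, so
\[
\omega(K):=\lim_k\beta_K(k)^{1/k}=\inf_k\beta_K(k)^{1/k}.
\]

\begin{defn}
An \'etale groupoid has \emph{subexponential growth} if $\omega(K)\leq1$ for all compact sets $K$.
\end{defn}

For a discrete group this means that all finitely generated subgroups have subexponential growth, and our argument is then very short. Let $B$ be a large ball and let $f=\sum_{u,v\in B}z_{uv}\delta_{uv}$, with independent random phases $z_{uv}$. Then $\|f\|_\red$ is at most about $|B|^{3/2}$. But each non-zero coefficient of $f^k$ is an integer polynomial in the phases, so its Mahler measure is at least $1$. This makes $r_{L^1}(f)$ about $|B|^2$ when the growth is exponential. For groupoids, the extra work is to replace indicator functions by continuous ones.

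Let $K$ be compact and symmetric with $\omega=\omega(K)>1$. Write $K$ as a union of $m$ compact subsets of open bisections. Fix $R\geq1$ and put $n=\beta_K(R)$ and $N=m^R$. Then $K^R=C_1\cup\dots\cup C_N$, where each $C_u$ is a compact subset of an open bisection. In particular $n\leq N$.

Some open set $W\supseteq K^R$ meets every $\G_x$ and every $\G^x$ in at most $n$ points. Otherwise, arbitrarily small compact neighbourhoods of $K^R$ would contain $n+1$ arrows with a common source, or with a common range. A subsequence would converge to $n+1$ such arrows in $K^R$, and these are distinct because $s$ and $r$ are locally injective.

Choose $\varphi_u\in C_c(\G)$ with values in $[0,1]$, equal to $1$ on $C_u$ and supported in an open bisection inside $W$. For an integer $T\geq2$, to be fixed later, define pointwise
\begin{gather*}
A_{t,u}=\{(T+1)\varphi_u\geq t\},\qquad \chi_{t,u}=\min\{1,((T+1)\varphi_u-t)_+\},\\
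\psi_{t,u}=\chi_{t,u}\prod_{v<u}(1-\chi_{t,v}).
\end{gather*}
Here $1\leq t\leq T+1$ for the sets and $1\leq t\leq T$ for the functions. The sets $A_{t,u}$ decrease with $t$ and contain $C_u$. The function $\psi_{t,u}\geq0$ vanishes outside $A_{t,u}$, and
\begin{equation}\label{eq:psi}
\sum_{v\leq u}\psi_{t,v}=1-\prod_{v\leq u}(1-\chi_{t,v})\leq1,\qquad\text{with equality on }A_{t+1,u}.
\end{equation}
For an $N\times N$ matrix $Z=(z_{uv})$ put
\[
f_{t,Z}=\sum_{u,v}z_{uv}\,\psi_{t,u}\star\psi_{t,v}\in C_c(\G).
\]
Let $\|Z\|_{(n)}$ be the largest operator norm of an $n\times n$ submatrix of $Z$.

\begin{lemma}\label{lem:upper}
We have $\|f_{t,Z}\|_\red\leq n\|Z\|_{(n)}$. Moreover, there are positive integers $d_{uv}$, increasing in each index, such that $Z(\zeta)=(\zeta^{d_{uv}})$ satisfies
\[
\int_\T\|Z(\zeta)\|_{(n)}\,d\zeta\leq5\sqrt{n\log(81N)},
\]
where $d\zeta$ is normalized Haar measure.
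\end{lemma}

\begin{proof}
For $y\in\Go$ consider the matrix
\[
M^y_{\alpha\beta}=\sum_{u,v}z_{uv}\psi_{t,u}(\alpha)\psi_{t,v}(\beta)\qquad(\alpha\in W\cap\G_y,\ \beta\in W\cap\G^y).
\]
Independently for each row $\alpha$, choose the label $u$ with probability $\psi_{t,u}(\alpha)$, and no label with the remaining probability. Do the same for the columns. Distinct rows get distinct labels, as do distinct columns, because each $\psi_{t,u}$ is supported in a bisection. So $M^y$ is an average of submatrices of $Z$ padded with zeros, and $\|M^y\|\leq\|Z\|_{(n)}$. For $\xi,\xi'\in\ell^2(\G_x)$ we have
\[
\langle f_{t,Z}\star\xi,\xi'\rangle=\sum_{\gamma\in\G_x}\sum_{\alpha,\beta}M^{r(\gamma)}_{\alpha\beta}\,\xi(\beta^{-1}\gamma)\overline{\xi'(\alpha\gamma)}.
\]
By the choice of $W$, we have $\sum_{\gamma,\beta}|\xi(\beta^{-1}\gamma)|^2\leq n\|\xi\|^2$ and $\sum_{\gamma,\alpha}|\xi'(\alpha\gamma)|^2\leq n\|\xi'\|^2$. The first claim follows from the Cauchy--Schwarz inequality.

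Now let $Z$ be uniformly distributed on $\T^{N\times N}$. The unit sphere of $\C^n$ has a $\frac14$-net with at most $81^n$ points. So $\|Z\|_{(n)}$ is at most twice the maximum of at most $(81N)^{2n}$ variables $Y=\operatorname{Re}\langle Z\xi,\xi'\rangle$, where $\xi,\xi'$ are fixed unit vectors. Each satisfies $\E e^{\theta Y}\leq e^{\theta^2/2}$ by Hoeffding's lemma. The usual maximal inequality gives $\E\|Z\|_{(n)}\leq4\sqrt{n\log(81N)}$.

Put $d_{uv}=Q^{(u-1)N+v}$. Testing against characters shows that the law of $Z(\zeta)$ converges weakly to the uniform law as $Q\to\infty$. So a large integer $Q$ will do.
\end{proof}

Put $d=\max d_{uv}$, which does not depend on $T$. Now fix $T$ with $d(1+\log T)\leq T$.

\begin{lemma}\label{lem:lower}
We have
\[
\frac1T\sum_{t=1}^T\int_\T\log r_{L^1}(f_{t,Z(\zeta)})\,d\zeta\geq2R\log\omega-1.
\]
\end{lemma}

\begin{proof}
Let $k\geq1$, and choose $x$ such that $S=K^{2Rk}\cap\G_x$ has at least $\omega^{2Rk}$ elements. Fix $\gamma\in S$. Let $e_t$ be the minimum of $\sum_{i=1}^kd_{u_iv_i}$ over all sequences with
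\[
\gamma\in A_{t,u_1}A_{t,v_1}\cdots A_{t,u_k}A_{t,v_k}.
\]
Then $0\leq e_1\leq\dots\leq e_{T+1}\leq dk$. The polynomial $P_{t,\gamma}(\zeta)=f_{t,Z(\zeta)}^k(\gamma)$ has non-negative coefficients and degree at most $dk$, and it is divisible by $\zeta^{e_t}$.

Take a factorization $\gamma=\alpha_1\beta_1\cdots\alpha_k\beta_k$ with $\alpha_i\in A_{t+1,u_i}$ and $\beta_i\in A_{t+1,v_i}$ that realizes $e_{t+1}$. For $0<\rho<1$, monotonicity of $d_{uv}$ and \eqref{eq:psi} give
\[
P_{t,\gamma}(\rho)\geq\prod_{i=1}^k\ \sum_{u\leq u_i,\ v\leq v_i}\rho^{d_{uv}}\psi_{t,u}(\alpha_i)\psi_{t,v}(\beta_i)\geq\rho^{e_{t+1}}.
\]
Write $P_{t,\gamma}(\zeta)=c\,\zeta^{e_t}\prod_j(\zeta-\zeta_j)$. Since $|\rho-\zeta_j|\leq(1+\rho)\max\{1,|\zeta_j|\}$, Jensen's formula gives
\[
\int_\T\log|P_{t,\gamma}|\,d\zeta=\log|c|+\sum_j\log^+|\zeta_j|\geq(e_{t+1}-e_t)\log\rho-dk\rho.
\]
Take $\rho=1/T$ and average over $t$. The sum telescopes, so
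\[
\frac1T\sum_{t=1}^T\int_\T\log|P_{t,\gamma}|\,d\zeta\geq-\frac{dk(1+\log T)}T\geq-k.
\]
By the inequality of arithmetic and geometric means,
\[
\log\|f_{t,Z(\zeta)}^k\|_I\geq\log|S|+\frac1{|S|}\sum_{\gamma\in S}\log|P_{t,\gamma}(\zeta)|.
\]
Hence the average of $\frac1k\log\|f^k_{t,Z(\zeta)}\|_I$ over $t$ and $\zeta$ is at least $2R\log\omega-1$. These integrands are uniformly bounded above, so the reverse Fatou lemma applies as $k\to\infty$.
\end{proof}

\begin{thm}\label{thm:growth}
For a second-countable locally compact Hausdorff \'etale groupoid $\G$, the following are equivalent:
\begin{enumerate}
\item $\G$ is quasi-Hermitian,
\item $\G$ has subexponential growth,
\item $\G$ is $\sigma$-quasi-Hermitian for every $\sigma$.
\end{enumerate}
\end{thm}

\begin{proof}
$(1)\Rightarrow(2)$. Otherwise some compact symmetric $K$ has $\omega=\omega(K)>1$. Proposition \ref{prop:AO}, Lemmas \ref{lem:upper} and \ref{lem:lower}, and concavity of the logarithm give
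\[
2R\log\omega-1\leq\log\Big(5\,\beta_K(R)^{3/2}\sqrt{\log(81m^R)}\Big)
\]
for every $R$. Dividing by $R$ and letting $R\to\infty$, we get $2\log\omega\leq\frac32\log\omega$, a contradiction.

$(2)\Rightarrow(3)$ is Hulanicki's argument \cite{Hul}. If $f=f^*$ is supported in a compact set $K$, then $\|f^k\|_I\leq\beta_K(k)^{1/2}\|f\|_\red^k$ by the Cauchy--Schwarz inequality. So $r_{L^1}(f)=\|f\|_\red$, and Proposition \ref{prop:AO} applies.

$(3)\Rightarrow(1)$ is trivial.
\end{proof}

\begin{corl}
A finitely generated group is quasi-Hermitian if and only if it has subexponential growth.
\end{corl}

\begin{rmk}
The \'etale hypothesis is needed. The Lie group $\R^2\rtimes\R$, where $t$ acts by $\operatorname{diag}(e^t,e^{-t})$, is unimodular and has exponential growth, but it is Hermitian \cite{LePo}.
\end{rmk}

\section{Hermitian twisted \'etale groupoids}\label{sec:twist}

The last two sections relied on positivity, which a twist destroys. Here we use arguments that are insensitive to phases. From now on we omit the symbol $\star$.

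We begin with groups. The idea of using generic matrices to exploit non-amenability is borrowed from \cite{Bar}. We need Kashin's theorem \cite{Kas}, see also \cite[Lecture 4]{Ball}: there is $c>0$ such that for every $n$ some orthogonal matrix $Z$ satisfies
\begin{equation}\label{eq:kashin}
\|v\|_1+\|Zv\|_1\geq c\sqrt n\,\|v\|_2\qquad(v\in\C^n).
\end{equation}
The complex case follows from the real one by taking real and imaginary parts.

\begin{prop}\label{prop:group}
A countable discrete group $\Gamma$ that is $\sigma$-quasi-Hermitian for some $\sigma$ is amenable.
\end{prop}

\begin{proof}
Put $\A=\ell^1(\Gamma,\sigma)$. We first claim that if $T\in M_n(\A)$ and $\|T\|_\red<1$, then $1-T$ is a limit of invertible elements of $M_n(\A)$. We may assume that the corner entry $T_{11}$ is finitely supported. Then $1-T_{11}$ is invertible in $\A$ by Proposition \ref{prop:AO}, which settles $n=1$.

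For $n>1$, block Gaussian elimination writes $1-T$ as $(1-T_{11})\oplus(1-T')$ multiplied on both sides by invertible matrices, where
\[
T'=T_{22}+T_{21}(1-T_{11})^{-1}T_{12}\in M_{n-1}(\A).
\]
Given $\zeta\in\ell^2(\Gamma)^{n-1}$, put $\xi=(1-T_{11})^{-1}T_{12}\zeta$. Then $T(\xi,\zeta)=(\xi,T'\zeta)$, which shows that $\|T'\|_\red\leq\|T\|_\red$. The claim follows by induction.

Suppose that $\Gamma$ is not amenable, and choose $\rho>0$ with $c/\sqrt\rho\geq7$. By Kesten's theorem there are $s_1,\dots,s_n\in\Gamma$ such that $\sum_is_i$ has norm at most $\rho n$ in the untwisted regular representation. Put $D=\operatorname{diag}(\delta_{s_1},\dots,\delta_{s_n})$. Let $Z$ be as in \eqref{eq:kashin}, and consider the unitary $U=DZ\in M_n(\A)$. On $\ell^1(\Gamma,\C^n)$ we use the norms
\[
\|\xi\|=\sum_g\|\xi(g)\|_2,\qquad|\xi|=\sum_g\|\xi(g)\|_1.
\]

Join two copies of $\Gamma$ by edges $(g,i)$ from $g$ to $s_ig$. Finite sets $E$ and $F$ on the two sides span at most $\rho n\sqrt{|E||F|}\leq\rho n(|E|+|F|)/2$ edges. So every finite subgraph has a vertex of degree at most $\rho n$. By deleting such vertices one at a time, we can assign the edges of any finite subgraph to their endpoints so that each vertex receives at most $\rho n$ edges. Regard $\xi$ as a function on the edges and apply the Cauchy--Schwarz inequality at each vertex. This gives
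\[
|\xi|\leq\sqrt{\rho n}\,(\|\xi\|+\|D\xi\|),
\]
first for finitely supported $\xi$ and then for all $\xi$. Apply this to $Z\xi$ and to $D^{-1}\xi$. Since $Z$ preserves $\|\cdot\|$ and $D$ preserves $|\cdot|$, we get from \eqref{eq:kashin} that
\[
c\sqrt n\,\|\xi\|\leq|\xi|+|Z\xi|\leq\sqrt{\rho n}\,(2\|\xi\|+\|U\xi\|+\|U^{-1}\xi\|).
\]
Thus $\|U\xi\|+\|U^{-1}\xi\|\geq5\|\xi\|$.

Let $1\leq|z|\leq2$ and $\eta=(z-U)\xi$. Then $\|U\xi\|\leq2\|\xi\|+\|\eta\|$ and $\|U^{-1}\xi\|\leq\|\xi\|+\|U^{-1}\|\|\eta\|$. So $z-U$ is bounded below on $\ell^1(\Gamma,\C^n)$. An operator that is bounded below and is a limit of invertible operators is invertible. By the claim, this applies to $2-U$. By connectedness it then applies to $z-U$ throughout the annulus.

Solving column by column, we find that $z-U$ is right invertible in $M_n(\A)$ for all $z\in\T$. It is then invertible on $\ell^2(\Gamma,\C^n)$, being normal. This is absurd, since $U$ is unitary.
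\end{proof}

We turn to the orbits. The next proof combines Omland's amplification of the resolvent \cite{Oml} with nested matrix units in the manner of Glimm \cite{Gli}. See \cite{Tes} for a related result on the Schur algebra.

\begin{prop}\label{prop:orbits}
If $\G$ is \'etale and $\ell^1(\G,\sigma)$ is Hermitian, then every orbit is a discrete subspace of $\Go$.
\end{prop}

\begin{proof}
We first construct real symmetric matrices $a_n$, of size $N_n$, for which
\[
C_n=\|(a_n-i)^{-1}\|_{\ell^1\to\ell^1}\geq(7/6)^n.
\]
Let $a_0=0$ and $N_0=1$. Given $a_n$, put $N_{n+1}=2N_n^2$, and define a symmetric permutation matrix $b_{n+1}$ on $\C^{N_n}\otimes\C^{N_n}\otimes\C^2$ by
\[
e_j\otimes e_k\otimes e_\epsilon\mapsto e_k\otimes e_j\otimes e_{1-\epsilon}\qquad(\epsilon=0,1).
\]
Put $a_{n+1}=a_n\otimes1\otimes1+b_{n+1}/(3C_n)$.

Let $R=(a_n-i)^{-1}$ and choose $j$ with $\|Re_j\|_1=C_n$. Expand $(a_{n+1}-i)^{-1}$ in a Neumann series around $R\otimes1\otimes1$ and apply it to $e_j\otimes e_j\otimes e_0$. The first two terms are
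\[
Re_j\otimes e_j\otimes e_0-\frac1{3C_n}Re_j\otimes Re_j\otimes e_1,
\]
and this vector has norm $\frac43C_n$. The rest has norm at most $C_n\sum_{k\geq2}3^{-k}=\frac16C_n$. So $C_{n+1}\geq\frac76C_n$.

Now suppose that $x$ is not isolated in its orbit, and put $V_0=\Go$. Given an open neighbourhood $V_{n-1}$ of $x$, choose $N_n/N_{n-1}$ arrows in $\G_x$ with distinct ranges in $V_{n-1}$. Surround them by open bisections with pairwise disjoint ranges inside $V_{n-1}$. Choose $w_{n,l}\in C_c(\G,\sigma)$ with values in $[0,1]$, supported in the $l$-th bisection and equal to $1$ near the $l$-th arrow. Let $V_n$ be an open neighbourhood of $x$ on which all the functions $w_{n,l}^*w_{n,l}\in C_c(\Go)$ equal $1$. Then
\[
w_{n,l}^*w_{n,l'}=0\quad(l\neq l'),\qquad w_{n,l}^*w_{n,l}w_{n+1,l'}=w_{n+1,l'}.
\]

For $\mathbf l=(l_1,\dots,l_n)$ put $u_{\mathbf l}=w_{1,l_1}\cdots w_{n,l_n}$. These $N_n$ functions are bounded by $1$ and supported in bisections with pairwise disjoint ranges, and $u_{\mathbf l}^*u_{\mathbf l}=w_{n,l_n}^*w_{n,l_n}$. So the vectors $u_{\mathbf l}\delta_x$ span an isometric copy $E_n$ of $\ell^1_{N_n}$ in $\ell^1(\G_x)$.

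Regard $b_n$ as an involution of the set of multi-indices of length $n$, and put $h_n=\sum_{\mathbf l}u_{b_n(\mathbf l)}u_{\mathbf l}^*$. Then $h_n=h_n^*$ and $\|h_n\|_I\leq1$. By the relations above, $h_n$ acts on $E_k$ as $b_n\otimes1$ for all $k\geq n$. Hence
\[
h=\sum_{n\geq1}\frac{h_n}{3C_{n-1}}
\]
is a self-adjoint element of $\ell^1(\G,\sigma)$ whose $k$-th partial sum acts on $E_k$ as $a_k$. Choose unit vectors $\xi_k\in E_k$ with $\|(a_k-i)\xi_k\|_1=1/C_k$. Then $\|(h-i)\xi_k\|_1\to0$, so $i$ is in the spectrum of $h$.
\end{proof}

Let $\G$ be \'etale and put $\A=\ell^1(\G,\sigma)$. For $f\in\A$, the function
\[
N_f(x)=\max\{\lambda(|f|)(x),\lambda(|f^*|)(x)\}
\]
belongs to $C_0(\Go)$. For a closed invariant set $F\subseteq\Go$, put $\A_F=\ell^1(\G|_F,\sigma)$, and let $J_F$ be the closure of $C_c(\G|_{\Go\setminus F})$ in $\A$.

\begin{lemma}\label{lem:restrict}
Restriction induces an isometric $*$-isomorphism $\A/J_F\cong\A_F$.
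\end{lemma}

\begin{proof}
Restriction is a contractive $*$-homomorphism that vanishes on $J_F$, and it has dense range by Tietze's theorem. Let $f\in C_c(\G,\sigma)$ and $\varepsilon>0$. Choose a continuous $\varphi:\Go\to[0,1]$ that equals $1$ near $F$ and vanishes wherever $N_f\geq\|f|_F\|_I+\varepsilon$. The pointwise product $f'=(\varphi\circ r)f(\varphi\circ s)$ satisfies $f-f'\in J_F$ and $\|f'\|_I\leq\|f|_F\|_I+\varepsilon$. So the induced map is isometric, and hence onto.
\end{proof}

Write $\sigma_x$ for the restriction of $\sigma$ to the isotropy group $\G^x_x$.

\begin{thm}\label{thm:herm}
Let $\G$ be a second-countable locally compact Hausdorff \'etale groupoid. Then $\ell^1(\G,\sigma)$ is Hermitian if and only if
\begin{enumerate}
\item every orbit is a discrete subspace of $\Go$, and
\item $\ell^1(\G^x_x,\sigma_x)$ is Hermitian for every $x\in\Go$.
\end{enumerate}
In that case $\G$ is amenable.
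\end{thm}

\begin{proof}
Suppose that $\A$ is Hermitian. Then (1) is Proposition \ref{prop:orbits}. So each $x$ is isolated in the closure $F$ of its orbit, and $\ell^1(\G^x_x,\sigma_x)$ is a closed $*$-subalgebra of $\A_F$. Lemma \ref{lem:restrict} now gives (2).

The isotropy groups are amenable by Proposition \ref{prop:group}. Each orbit is open in its closure, so distinct orbits have distinct closures and the orbit space is $T_0$. A groupoid with $T_0$ orbit space and amenable isotropy groups is amenable \cite[Chapter 9]{Wms}.

Conversely, assume (1) and (2). Let $y=z-h$ with $h=h^*\in\A$ and $z\notin\R$, and suppose that $y$ is not left invertible in $\A^+$. Let $\mathcal F$ be the family of closed invariant sets $F$ for which the image of $y$ in $\A_F^+$ is not left invertible. Note that $\Go\in\mathcal F$ and $\emptyset\notin\mathcal F$. By Lemma \ref{lem:restrict}, $F\notin\mathcal F$ if and only if $1-gy\in J_F$ for some $g\in\A^+$.

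Suppose that such an $F$ is the intersection of a chain of closed invariant sets $F_i$. The compact set $\{N_{1-gy}\geq\frac12\}$ misses $F$, so it misses some $F_i$, and then $F_i\notin\mathcal F$. By Zorn's lemma $\mathcal F$ therefore has a minimal element. Restricting $\G$ to it, we may assume that $\mathcal F=\{\Go\}$.

If $\Go=F_1\cup F_2$ with $F_1,F_2$ proper, closed and invariant, choose $g_1,g_2$ with $1-g_jy\in J_{F_j}$. Then $(1-g_1y)(1-g_2y)=0$, which makes $y$ left invertible. Since this is excluded, every non-empty open invariant set is dense. Baire's theorem, applied to the saturations of a countable basis, gives a dense orbit $O$. By (1), the points of $O$ are isolated in $\Go$. By minimality, $1-gy\in J_{\Go\setminus O}$ for some $g\in\A^+$.

Fix $x\in O$. For a finite set $E$ with $x\in E\subseteq O$, put $P_E=1_E\in\A$. Then $J_{\Go\setminus O}$ lies in the closure of $\bigcup_E\A P_E$. Choosing an arrow from $x$ to each point of $E$ gives
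\[
P_E\A P_E=\ell^1(\G|_E,\sigma)\cong M_{|E|}(\ell^1(\G^x_x,\sigma_x)),
\]
which is Hermitian by (2). Its representation on $P_E\ell^2(\G_x)$ gives the reduced norm of the transitive groupoid $\G|_E$. So by Proposition \ref{prop:AO}, the representation of $\A$ on $\ell^2(\G_x)$ satisfies the hypothesis of Lemma \ref{lem:corner}. That lemma shows that $y$ is left invertible, a contradiction.
\end{proof}

\begin{rmk}
For the trivial twist, (2) says by \cite{Oml} that all isotropy groups are FC-hypercentral. A version of (2) for quasi-Hermitian ample groupoids is in \cite[Proposition 4.2]{AO}.
\end{rmk}

\begin{rmk}
The groupoid $\T\rtimes\Z$ of an irrational rotation is quasi-Hermitian by Theorem \ref{thm:growth}, but $\ell^1(\T\rtimes\Z)$ is not Hermitian by Theorem \ref{thm:herm}. This contradicts the abelian case of \cite[Corollary 5.6]{AO}. The reason is that the homomorphism in \cite[Lemma 5.5]{AO} has dense range but need not be surjective. The results quoted in Proposition \ref{prop:AO} do not depend on that lemma.
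\end{rmk}

\section{Non-amenable Hermitian twisted groups}\label{sec:example}

We now show that a twist cannot be allowed in Theorem \ref{thm:amen}, and that the amenability statement of Theorem \ref{thm:herm} fails outside the \'etale case. Non-amenable groups with twisted weak containment already appear in \cite{BEW}. The point here is that the $L^1$-algebra is Hermitian.

Let $\Gamma$ be a countable group with identity $e$. Let $I\subseteq\Z\Gamma$ be the augmentation ideal, viewed as a discrete abelian group, and let $K$ be its compact dual. The group $\Gamma$ acts on $K$ by $\langle gk,a\rangle=\langle k,g^{-1}a\rangle$. The semidirect product $G=K\rtimes\Gamma$ is second-countable, locally compact and unimodular. Define
\[
\sigma((k,g),(k',g'))=\langle k',g^{-1}-1\rangle.
\]
This function is continuous and normalized. It is a $2$-cocycle because
\[
(gg')^{-1}-1=(g'^{-1}-1)+g'^{-1}(g^{-1}-1).
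\]

\begin{thm}\label{thm:example}
For every countable group $\Gamma$, the algebra $L^1(G,\sigma)$ is Hermitian. If $\Gamma$ is not amenable, then neither is $G$.
\end{thm}

\begin{proof}
The second statement holds because $\Gamma$ is a quotient of $G$.

For the first, consider the affine action $g\cdot a=g(a+1)-1$ of $\Gamma$ on $I$. It is free. Indeed, if $g$ fixes $a$, then the finitely supported function $a+1$ on $\Gamma$ is constant on the cosets of $\langle g\rangle$. So the order of $g$ is finite and divides the sum of the values of $a+1$, which is $1$.

For $a\in I$ and $g\in\Gamma$, let $v_{a,g}\in C_c(G,\sigma)$ be $(k,g)\mapsto\overline{\langle k,a\rangle}$ on $K\times\{g\}$ and zero elsewhere. These functions span a dense subspace of $\A=L^1(G,\sigma)$. With normalized Haar measure on $K$,
\[
(v_{a,g}v_{a',g'})(k,gg')=\int_K\overline{\langle k(gk')^{-1},a\rangle}\ \overline{\langle k',a'\rangle}\,\langle k',g^{-1}-1\rangle\,dk'.
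\]
By orthogonality of characters, this vanishes unless $g^{-1}a-a'+g^{-1}-1=0$. Hence
\[
v_{a,g}v_{a',g'}=\begin{cases}v_{a,gg'}&\text{if }a=g\cdot a',\\0&\text{otherwise.}\end{cases}
\]

For a finite set $F\subseteq I$, the sum $P_F=\sum_{a\in F}v_{a,e}$ is thus a self-adjoint idempotent, and $\bigcup_F\A P_F$ is dense in $\A$. The corner $P_F\A P_F$ is the closed span of those $v_{a,g}$ for which $a$ and $g^{-1}\cdot a$ lie in $F$. By freeness it is finite-dimensional. The regular representation is faithful, so it satisfies the hypothesis of Lemma \ref{lem:corner} for the idempotents $P_F$. Finally, if $y=z-h$ with $h=h^*\in\A$ and $z\notin\R$, then $1-z^{-1}y\in\A$. The lemma shows that $y$ is left invertible, so $\A$ is Hermitian.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADR} C. Anantharaman-Delaroche and J. Renault, \emph{Amenable groupoids}, Monogr. Enseign. Math. 36, Geneva, 2000.

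\bibitem{AuBo} A. Austad and C. B\"onicke, \emph{Growth conditions for \'etale groupoids: amenability and comparison}, arXiv:2605.16013.

\bibitem{AO} A. Austad and E. Ortega, \emph{Groupoids and Hermitian Banach $*$-algebras}, Internat. J. Math. 33 (2022). Numbering follows arXiv:2105.14793.

\bibitem{Ball} K. Ball, \emph{An elementary introduction to modern convex geometry}, in: Flavors of geometry, MSRI Publ. 31, 1997, 1--58.

\bibitem{Bar} L. Bartholdi, \emph{Amenability of groups is characterized by Myhill's theorem}, with an appendix by D. Kielak, J. Eur. Math. Soc. 21 (2019).

\bibitem{BEW} A. Buss, S. Echterhoff and R. Willett, \emph{Amenability and weak containment for actions of locally compact groups on $C^*$-algebras}, Mem. Amer. Math. Soc. 301 (2024).

\bibitem{Car} T. K. Carne, \emph{A transmutation formula for Markov chains}, Bull. Sci. Math. 109 (1985), 399--405.

\bibitem{Gli} J. Glimm, \emph{Type I $C^*$-algebras}, Ann. of Math. 73 (1961), 572--612.

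\bibitem{Hul} A. Hulanicki, \emph{On the spectral radius of hermitian elements in group algebras}, Pacific J. Math. 18 (1966), 277--287.

\bibitem{Jen} J. W. Jenkins, \emph{Symmetry and nonsymmetry in the group algebras of discrete groups}, Pacific J. Math. 32 (1970), 131--145.

\bibitem{Kai} V. A. Kaimanovich, \emph{Amenability and the Liouville property}, Israel J. Math. 149 (2005), 45--85.

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983), 457--490.

\bibitem{Kas} B. S. Kashin, \emph{Diameters of some finite-dimensional sets and classes of smooth functions}, Izv. Akad. Nauk SSSR Ser. Mat. 41 (1977), 334--351.

\bibitem{Kra} J. Kranz, \emph{Topological and measurewise amenability for locally compact groupoids}, arXiv:2611.10010.

\bibitem{Lep} H. Leptin, \emph{On symmetry of some Banach algebras}, Pacific J. Math. 53 (1974), 203--206.

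\bibitem{LePo} H. Leptin and D. Poguntke, \emph{Symmetry and nonsymmetry for locally compact groups}, J. Funct. Anal. 33 (1979), 119--134.

\bibitem{Oml} T. Omland, \emph{Discrete hermitian groups are FC-hypercentral}, arXiv:2610.40226.

\bibitem{Palma} R. Palma, \emph{Quasi-symmetric group algebras and $C^*$-completions of Hecke algebras}, in: Operator algebra and dynamics, Springer Proc. Math. Stat. 58, 2013.

\bibitem{Palmer} T. W. Palmer, \emph{Banach algebras and the general theory of $*$-algebras, Vol. II}, Cambridge Univ. Press, 2001.

\bibitem{SaWi} E. Samei and M. Wiersma, \emph{Quasi-Hermitian locally compact groups are amenable}, Adv. Math. 359 (2020), 106897.

\bibitem{SiWi} A. Sims and D. P. Williams, \emph{Amenability for Fell bundles over groupoids}, Illinois J. Math. 57 (2013), 429--444.

\bibitem{Tes} R. Tessera, \emph{The Schur algebra is not spectral in $B(\ell^2)$}, Monatsh. Math. 164 (2011).

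\bibitem{Var} N. Th. Varopoulos, \emph{Long range estimates for Markov chains}, Bull. Sci. Math. 109 (1985), 225--252.

\bibitem{Will} R. Willett, \emph{A non-amenable groupoid whose maximal and reduced $C^*$-algebras are the same}, M\"unster J. Math. 8 (2015), 241--252.

\bibitem{Wms} D. P. Williams, \emph{A tool kit for groupoid $C^*$-algebras}, Math. Surveys Monogr. 241, Amer. Math. Soc., 2019.

\end{thebibliography}

\end{document}
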